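\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{\textbf{Remark}}
\numberwithin{equation}{thm}
\newcommand{\newpara}{\medskip\noindent\refstepcounter{thm}{\bf(\thethm)\;}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ps}{[\![t]\!]}
\newcommand{\ls}{(\!(t)\!)}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\title{\textbf{Hasse Principle for Simply Connected Groups over Fields of Arithmetic Power Series}}
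\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a finite extension of the fraction field of $\Z\ps$ and let $G$ be a semisimple simply connected $K$-group. We prove that a $G$-torsor is trivial if it becomes trivial after extending scalars to $\Frac(\Z_p\ps)$ for every prime $p$ and to $\R\ls$. There is no restriction on the type of $G$, on its Tits algebras or on its ramification, and no prime is excluded. The same theorem holds for integer power series that converge in the open unit disc. It follows that a torsor over $\Q(t)$ with points over $\R(t)$ and over every $\Q_p(t)$ has a point whose coordinates are quotients of integer power series with coefficients of polynomial growth. This is Colliot-Th\'el\`ene's conjectural Hasse principle for curves over number fields, with polynomials replaced by series converging in the unit disc.
\end{abstract}

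\ \ {\bf MSC classes:} \ 11E72, 20G30, 14G12

\section{Introduction}

Torsors under a semisimple simply connected group over a number field satisfy the Hasse principle, by theorems of Kneser, Harder and Chernousov. For fields attached to arithmetic surfaces, the corresponding problem has a local part and a global part.

The local part concerns one prime $p$ at a time. Colliot-Th\'el\`ene, Parimala and Suresh \cite{CTPS} conjectured a Hasse principle with respect to discrete valuations over function fields of $p$-adic curves. Hu \cite[Question~1.3]{Hu} asked the same question for two-dimensional henselian local domains with finite residue field, such as $\Z_p\ps$. For results on classical groups see \cite{Hu}, \cite{Pr}, \cite{PPS}, \cite{PS}, and for twisted flag varieties and retract rational groups see \cite{GP1}, \cite{GP2}.

The global part asks whether solutions at the various primes can be assembled. It is expressed by a conjecture of Colliot-Th\'el\`ene.

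\begin{conj}[{cf.\ \cite{PP}}]\label{conj}
Let $X$ be a smooth geometrically integral curve over a number field $k$ and let $G$ be a semisimple simply connected $k$-group. Then the map
\[
H^1(k(X),\,G)\lra\prod_{w}H^1(k_w(X),\,G),
\]
where $w$ runs over the places of $k$, has trivial kernel.
\end{conj}

Parimala and Preeti \cite{PP} proved this for several families of groups. Like \cite{Hu}, they work type by type and impose conditions on the indices of the division algebras involved. In this paper we solve the global problem for all simply connected groups at once, with the arithmetic surface replaced by a formal or analytic neighbourhood of a horizontal curve.

\newpara\label{setup}
Let $v$ run over the places of $\Q$. A family of subrings $A_v\subseteq\Q_v\ps$ will be called \emph{admissible} if

(1) $A_p\supseteq\Z_p\ps$ for every prime $p$, with equality for almost all $p$;

(2) $A_\infty$ contains every real power series whose coefficients are bounded.

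\noindent For such a family we put
\[
A=\{f\in\Q\ps\mid f\in A_v\text{ for all }v\},\qquad F=\Frac(A),\qquad F_v=\Frac(A_v).
\]
The main examples have $A_p=\Z_p\ps$ for all $p$ and one of the following choices at infinity.

(a) $A_\infty=\R\ps$. Then $A=\Z\ps$.

(b) $A_\infty$ is the ring of series converging for $|t|<1$. Then $A$ is Harbater's ring $\Z\{t\}$ of convergent arithmetic power series \cite{Hb1}.

(c) $A_\infty$ is the ring of series $\sum a_nt^n$ of \emph{polynomial growth}, meaning that $a_n=O(n^c)$ for some $c$. Then $A$ is the ring of integer series of polynomial growth.

\medskip

Our main results are the following two theorems.

\begin{thm}\label{thmA}
Let $(A_v)$ be an admissible family, $K$ a finite extension of $F$ and $G$ a semisimple simply connected group over $K$. Then the natural map
\[
H^1(K,\,G)\lra\prod_v H^1(K\otimes_FF_v,\,G)
\]
is injective.
\end{thm}

\begin{thm}\label{thmB}
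Let $X$ be a smooth geometrically integral curve over a number field $k$. Let $G$ be a semisimple simply connected group over $k(X)$, and let $Y$ be a $G$-torsor that has a point over $k_w(X)$ for every place $w$ of $k$. Fix a nonconstant $t\in k(X)$ and regard $Y$ as an affine $\Q(t)$-variety by Weil restriction. Then:

$(\mathrm{i})$ $Y$ has a point whose coordinates are quotients of integer power series of polynomial growth;

$(\mathrm{ii})$ $Y$ has a point whose coordinates are quotients of integer power series that are algebraic over $\Q(t)$.
\end{thm}

Combined with the local theorem of Hu, Theorem~\ref{thmA} gives a Hasse principle with respect to the set $\Omega_K$ of all discrete valuations of $K$. We use the names of types and the finite set of primes $S(G)$ introduced in \cite[(1.4), (1.5)]{Hu}.

\begin{coro}\label{corC}
Let $K$ be a finite extension of $\Frac(\Z[1/N]\ps)$. Let $G$ be a semisimple simply connected $K$-group whose almost simple factors have type
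\[
{}^1A_n^*,\quad {}^2A_n^*\text{ of odd index},\quad B_n,\quad C_n^*,\quad D_n^*,\quad F_4^{red}\quad\text{or}\quad G_2 .
\]
If every prime in $S(G)$ divides $N$, then $H^1(K,G)\to\prod_{w\in\Omega_K}H^1(K_w,G)$ has trivial kernel.
\end{coro}

\begin{remark}
(1) Theorem~\ref{thmA} includes trialitarian groups and anisotropic groups of types $E_6$, $E_7$ and $E_8$. For example, two $K$-groups of type $E_8$ are isomorphic if they are so over every $K\otimes_FF_v$. It also gives the local-global principle for reduced norms from a central simple $K$-algebra of any index. Some hypothesis on $G$ is needed, since a torsor under a $\Q$-torus that violates the Hasse principle has no point over $\Q\ls$.

(2) We do not prove Conjecture~\ref{conj}. The series in Theorem~\ref{thmB}~(i) converge for $|t|<1$. An integer series with any larger radius of convergence is a polynomial. So any improvement of the radius would give the conjecture, even for groups defined only over $k(X)$. Our construction rounds infinitely many real numbers and cannot pass the radius $1$. Nor do we treat the local problem over $\Z_p\ps$.
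\end{remark}

The proof does not go through the groups type by type. Section~\ref{sec2} collects the tools. In Section~\ref{sec3} we work over $k\ls$, for a number field $k$. We show that the reductive quotient of any parahoric subgroup satisfies the Hasse principle and weak approximation. This yields a point of the torsor over $\Q\ls$ which can be approximated over every $F_v$. In Section~\ref{sec4} we correct such a point, one coefficient at a time, to a point over $F$. Section~\ref{sec5} concludes.

Several ideas come from earlier work. Patching over the integers goes back to Harbater \cite{Hb1}, \cite{Hb2}; see also Poineau \cite{Po}. Factorization near the identity of an algebraic group is due to Harbater, Hartmann and Krashen \cite{HHK}, and was carried out for nonrational reductive groups by Gille and Parimala \cite{GP1}. Approximation by means of maximal tori is Harder's method \cite{Hd1}. A relation between parahoric subgroups and quasi-trivial tori already appears in the proof of \cite[Thm.~5.5]{CTPS}. For groups of type $A_n$ over $k\ls$, see also the results of Parimala--Suresh and of \v{C}esnavi\v{c}ius on the Rost invariant, described in \cite[\S1]{Ce}.

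\section{Background and preliminary lemmas}\label{sec2}

All fields have characteristic $0$, reductive groups are connected, and torsors are right torsors. A field of Laurent series carries its $t$-adic topology, whatever its field of coefficients.

\subsection{Charts and approximation}

\newpara\label{chart}
Let $G$ be a reductive group of dimension $d$ over a field $E$. A \emph{chart} of $G$ is an $E$-morphism $u:U\to G$, with $U$ an open neighbourhood of $0$ in $\mathbb{A}^d_E$, such that $u(0)=1$ and $u$ is \'etale at $0$.

Charts exist. Indeed, $G$ is unirational \cite[18.2]{Bo}, so there is a dominant morphism to $G$ from an open subset of an affine space. It is smooth at some $E$-point. It remains to translate the source and the target and to restrict to a suitable linear subspace.

Suppose that $E$ is dense in a complete discretely valued field $L$. Then the closure of $G(E)$ in $G(L)$ contains $u(U(L))$. By the inverse function theorem, this closure is an open subgroup.

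\medskip

For a semisimple group $G$ over a field $L$, let $N(G,L)$ be the subgroup of $G(L)$ generated by the images $f(Q(L))$, where $f:Q\to G$ runs over the $L$-homomorphisms from quasi-trivial tori. It is a normal subgroup.

\begin{lemma}\label{harder}
Let $G$ be a semisimple group over a complete discretely valued field $L$, and put $N=N(G,L)$.

$(\mathrm{i})$ The subgroup $N$ is open, and $G(L)/N$ has finite exponent.

$(\mathrm{ii})$ If $G$ is defined over a dense subfield $E\subseteq L$, then $N$ lies in the closure of $G(E)$.
\end{lemma}

\begin{proof}
(i) Let $n$ be the order of the automorphism group of the root system. A maximal torus $T$ is split by an extension $L'/L$ of degree dividing $n$. The norm map $R_{L'/L}(T_{L'})\to T$ has a quasi-trivial source, and its image on $L$-points contains all $n$-th powers. Hence $g^n\in N$ for every regular semisimple $g\in G(L)$.

The map $g\mapsto g^n$ is \'etale near $1$, and every nonempty open subset of $G(L)$ contains regular semisimple elements. So $N$ is open. Every coset of $N$ then contains a regular semisimple element, so $n$ kills $G(L)/N$.

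(ii) Let $H$ be the closure of $G(E)$, which is open by (\ref{chart}). Let $f:Q\to G$ be as above and let $T$ be a maximal $L$-torus containing $f(Q)$. Choose a regular element $x\in\Lie(T)$. The map
\[
G\times\Lie(T)\lra\Lie(G),\qquad (h,x')\longmapsto \mathrm{Ad}(h)x'
\]
is smooth at $(1,x)$. So there are $h\in H$ and a regular $x'\in\Lie(T)$ such that $\mathrm{Ad}(h)x'$ is defined over $E$. Its centralizer $T_0=hTh^{-1}$ is then an $E$-torus. After conjugating by $h$, we may assume $f(Q)\subseteq T_0$.

Choose a flasque resolution $1\to S\to Q_0\to T_0\to 1$ over $E$ \cite{CTS}. An extension of a quasi-trivial torus by a flasque torus splits, so $f$ lifts to $Q_0$ over $L$. As $Q_0$ is open in an affine space, $Q_0(E)$ is dense in $Q_0(L)$. Hence $f(Q(L))\subseteq H$.
\end{proof}

\subsection{Buildings}

\newpara\label{BT}
Let $k$ be a field with absolute Galois group $\Gamma$. Put $L=k\ls$ and $\cO=k\ps$, and let $L^{\nr}$ and $\cO^{\nr}$ be their maximal unramified extensions. Let $G$ be an absolutely simple simply connected $L$-group. By Steinberg's theorem, $G$ is quasi-split over $L^{\nr}$ and every $G$-torsor has an $L^{\nr}$-point.

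Let $\cB$ be the building of $G$ over $L^{\nr}$. It is a simplicial complex whose vertices are labelled by the set $\Delta$ of nodes of the local Dynkin diagram. The \emph{type} of a facet is the set of labels of its vertices, so alcoves have type $\Delta$. The group $\Gamma$ acts compatibly on $\cB$ and on $\Delta$. Let $G(L)^+$ be the subgroup generated by the $L$-points of the unipotent radicals of parabolic $L$-subgroups. We use the following results of Bruhat and Tits (see \cite[\S\S4.6, 5.1, 5.2]{BT2}, \cite{BT3} and \cite[\S\S2--3]{Ti}).

\smallskip
(B1) The group $G(L^{\nr})$ preserves types and is transitive on the facets of each type.

\smallskip
(B2) There are $\Gamma$-stable facets, and $G(L)^+$ is transitive on the maximal ones. (These give the chambers of the building over $L$; there is only one if $G$ is anisotropic.) Consequently $G(L)^+$ is transitive on the $\Gamma$-stable facets of any given type.

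\smallskip
(B3) If $\phi$ is a $\Gamma$-stable facet, its stabilizer in $G(L^{\nr})$ is $\cG_\phi(\cO^{\nr})$ for a smooth affine $\cO$-model $\cG_\phi$ of $G$ with connected fibres. Let $M_\phi$ be the reductive quotient of the special fibre. By Hensel's lemma, $\cG_\phi(\cO)\to M_\phi(k)$ is surjective, and a $\cG_\phi$-torsor is trivial if the induced $M_\phi$-torsor is.

\smallskip
(B4) The facets having $\phi$ as a face correspond bijectively and $\Gamma$-equivariantly to the parabolic subgroups of $M_\phi$ over $\overline{k}$. Two of them have the same type exactly when the parabolic subgroups are conjugate.

\smallskip
(B5) An extension of the field $k$ does not change $\Delta$. It induces an embedding of buildings that respects types and Galois actions, and the formation of $\cG_\phi$ commutes with it.

\smallskip
From (B2) and (B3) we get, for every $\Gamma$-stable facet $\phi$,
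\begin{equation}\label{dec}
G(L)=G(L)^+\cdot\cG_\phi(\cO).
\end{equation}

\subsection{Reductive groups over number fields}

\newpara\label{NF}
Let $M$ be a reductive group over a number field $k$. Its algebraic fundamental group $\pi_1(M)$ is the quotient of the cocharacter lattice by the coroot lattice, viewed as a Galois module. We need two results.

(N1) (Harder \cite[Satz~4.3.3]{Hd2}; see also \cite{Bv}.) The variety of parabolic subgroups of $M$ of a given Galois stable type satisfies the Hasse principle.

(N2) (Sansuc \cite{Sa}, in the form given in \cite[\S\S3, 6 and Th\'eor\`eme~9.4]{CT}.) There is an exact sequence of Galois modules
\[
0\lra S_*\lra P_*\lra\pi_1(M)\lra 0,
\]
where $P_*$ is a permutation lattice and $S_*$ is the cocharacter lattice of a flasque torus $S$, with the following properties. The kernel of $H^1(k,M)\to\prod_wH^1(k_w,M)$ is in bijection with the kernel of $H^2(k,S)\to\prod_wH^2(k_w,S)$. The defect of weak approximation for $M$ is the cokernel of $H^1(k,S)\to\bigoplus_wH^1(k_w,S)$.

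\begin{lemma}\label{sansuc}
Let $M$ be a reductive group over a number field $k$. Suppose that there is an exact sequence of Galois modules $0\to\Z\to P\to\pi_1(M)\to 0$, with $P$ a permutation lattice and $\Z$ the trivial module. Then $M$-torsors satisfy the Hasse principle, and $M(k)$ is dense in $\prod_wM(k_w)$.
\end{lemma}

\begin{proof}
The fibre product of $P$ and $P_*$ over $\pi_1(M)$ is an extension of $P$ by $S_*$, and also an extension of $P_*$ by $\Z$. Both extensions split, because $S_*$ and $\Z$ have vanishing $H^1$ for all open subgroups of the Galois group. So $S_*\oplus P\cong\Z\oplus P_*$, and $S$ is a direct factor of a quasi-trivial torus. By Hilbert's Theorem~90 and the Hasse principle for Brauer groups, both groups in (N2) vanish.
\end{proof}

\section{Laurent series over a number field}\label{sec3}

\subsection{Fundamental groups of parahoric quotients}

\begin{lemma}\label{pi1}
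With notation as in $(\ref{BT})$, let $\phi$ be a $\Gamma$-stable facet of type $I$. Then there is an exact sequence of $\Gamma$-modules
\[
0\lra\Z\lra\Z[I]\lra\pi_1(M_\phi)\lra 0 .
\]
\end{lemma}

\begin{proof}
Choose an alcove $C$ having $\phi$ as a face, and a maximal $L^{\nr}$-split torus $S$ whose apartment contains $C$. For $i\in\Delta$, let $a_i$ be the gradient of the simple affine root that vanishes on the wall of $C$ opposite to the vertex labelled $i$. Let $a_i^\vee\in X_*(S)$ be its coroot. By \cite[3.5]{Ti}, the group $M_\phi$ has over $\overline{k}$ the cocharacter lattice $X_*(S)$ and the simple coroots $a_i^\vee$, $i\notin I$. Consider the map
\[
\kappa:\ \Z[\Delta]\lra X_*(S),\qquad i\longmapsto a_i^\vee .
\]
Since $C$ is a simplex, the kernel of $\kappa$ is generated by one element $c$ whose coefficients are all positive.

We claim that $\kappa$ is surjective. Over $L^{\nr}$, the group $G$ is the quasi-split form attached to a diagram automorphism $\sigma$, possibly trivial. As $G$ is simply connected, $X_*(S)$ has a basis consisting of the sums $\beta_o$ over the $\sigma$-orbits $o$ of simple coroots. By conjugacy we may take for $C$ the standard alcove. Then all the $a_i$ but one are the simple relative roots. The coroot of the simple relative root indexed by $o$ is $\beta_o$, unless $o$ consists of two adjacent nodes, in which case it is $2\beta_o$. This exception occurs only for the middle orbit in type ${}^2A_{2m}$. In that case the remaining $a_i$ is the restriction of the negative of the highest root, with coroot $-\sum_o\beta_o$. So the image of $\kappa$ always contains every $\beta_o$.

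It follows that $\pi_1(M_\phi)$ is the quotient of $\Z[I]$ by the image of $c$, and this image is nonzero. Let $\gamma\in\Gamma$. Choose $g\in\cG_\phi(\cO^{\nr})$ such that $g\gamma$ preserves $S$ and $C$. Then $g\gamma$ permutes the $a_i^\vee$ according to the action of $\gamma$ on $\Delta$. It fixes $c$, by positivity. Inner automorphisms act trivially on $\pi_1(M_\phi)$, so the sequence is $\Gamma$-equivariant.
\end{proof}

\subsection{The Hasse principle}

\newpara\label{weil}
For the rest of this section, $k$ is a number field, $L=k\ls$, and $L_w=k_w\ls$ for a place $w$ of $k$. We write $\cO_w=k_w\ps$, and $\Gamma_w$ for the absolute Galois group of $k_w$.

A finite extension of $L$ has the form $L'=k'(\!(s)\!)$ with $t=cs^e$ and $c\in k'^*$, and
\[
L'\otimes_LL_w=\prod_{w'\mid w}k'_{w'}(\!(s)\!).
\]
A simply connected $L$-group is a product of Weil restrictions of absolutely simple ones, and a Weil restriction of a quasi-trivial torus is quasi-trivial. So it suffices to prove the next two propositions for absolutely simple groups.

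\begin{prop}\label{HP}
Let $G$ be a semisimple simply connected $L$-group and $Y$ a $G$-torsor. If $Y(L_w)\neq\emptyset$ for every place $w$, then $Y(L)\neq\emptyset$.
\end{prop}

\begin{proof}
Assume $G$ absolutely simple. The building of the twisted group $\mathrm{Aut}_G(Y)$ is
\[
\cB'=Y(L^{\nr})\times^{G(L^{\nr})}\cB .
\]
By (B1), its vertices are labelled by the same $\Gamma$-set $\Delta$. A point $y\in Y(L^{\nr})$ defines a type-preserving isomorphism $y:\cB\to\cB'$, which is $\Gamma$-equivariant if $y\in Y(L)$. The same holds over $L_w$.

We first find $\Gamma$-stable facets of the same type in $\cB$ and $\cB'$. Let $\phi$ and $\phi'$ be maximal $\Gamma$-stable facets of $\cB$ and $\cB'$, with types $I$ and $I'$. Put $J=I\cup I'$, a $\Gamma$-stable subset of $\Delta$.

Fix a place $w$. Since $Y(L_w)\neq\emptyset$, the maximal $\Gamma_w$-stable facets of the two buildings over $L_w^{\nr}$ all have the same type $I_w$, by (B2). Each of $\phi$ and $\phi'$ is a face of such a facet, so $J\subseteq I_w$. Thus $\phi$ is a face of a $\Gamma_w$-stable facet of type $J$. By (B4), the variety of parabolic subgroups of $M_\phi$ corresponding to $J$ has a $k_w$-point.

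By (N1), this variety has a $k$-point. So $\phi$ is a face of a $\Gamma$-stable facet of type $J$, and maximality gives $J=I$. By symmetry, $I=I'$.

Now consider the set
\[
\{y\in Y(L^{\nr})\mid y(\phi)=\phi'\}.
\]
It is $\Gamma$-stable, and by (B1) and (B3) it is a principal homogeneous set under $\cG_\phi(\cO^{\nr})$. It therefore defines a $\cG_\phi$-torsor $\mathcal{Y}$ over $\cO$ with generic fibre $Y$.

Let $y_w\in Y(L_w)$. The facet $y_w^{-1}(\phi')$ is $\Gamma_w$-stable of type $I$. By (B2), it equals $g\phi$ for some $g\in G(L_w)$, and then $y_wg\in\mathcal{Y}(\cO_w)$. So the $M_\phi$-torsor induced by $\mathcal{Y}$ has a point over every $k_w$. It is trivial by Lemmas~\ref{pi1} and \ref{sansuc}. By (B3), $\mathcal{Y}(\cO)\neq\emptyset$.
\end{proof}

\subsection{An approximation theorem}

\begin{prop}\label{WA}
Let $G$ be a semisimple simply connected $L$-group and put $N_w=N(G,L_w)$. Then $N_w=G(L_w)$ for almost all $w$, and the natural map
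\[
G(L)\lra\prod_wG(L_w)/N_w
\]
is surjective.
\end{prop}

\begin{proof}
Assume $G$ absolutely simple. Fix a place $w$ and a $\Gamma_w$-stable facet $\psi$ of the building over $L_w^{\nr}$.

By Lemma~\ref{harder}~(i), the group $G(L_w)/N_w$ has finite exponent. The groups of points of unipotent groups are divisible, so $G(L_w)^+\subseteq N_w$. Next, $N_w$ is open, so it contains a congruence subgroup of $\cG_\psi(\cO_w)$. Modulo that subgroup, the kernel of $\cG_\psi(\cO_w)\to M_\psi(k_w)$ has a finite normal series whose quotients are $k_w$-vector spaces. These are divisible, so the whole kernel lies in $N_w$. By \eqref{dec} and (B3), we obtain a surjective homomorphism
\[
\rho_{\psi,w}:\ M_\psi(k_w)\lra G(L_w)/N_w .
\]
Its kernel contains all $n$-th powers for some $n\ge1$, and is therefore open for the $w$-adic topology.

Now fix a $\Gamma$-stable facet $\phi$ of $\cB$. For almost all $w$, the group $M_\phi$ is quasi-split over $k_w$. For such $w$, by (B4) there is a $\Gamma_w$-stable alcove $\psi$, and $M_\psi$ is a torus. Lemma~\ref{pi1}, applied over $k_w$, gives an exact sequence of tori
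\[
1\lra\mathbb{G}_m\lra Q\lra M_\psi\lra 1
\]
with $Q$ quasi-trivial. Hence $Q(k_w)\to M_\psi(k_w)$ is surjective.

A maximal torus of the special fibre of $\cG_\psi$ maps isomorphically onto $M_\psi$. So we have a homomorphism from $Q$ to the special fibre. Since $\cG_\psi$ is smooth and affine and $\cO_w$ is complete, it lifts to a homomorphism $Q_{\cO_w}\to\cG_\psi$ \cite[XI, 4.2]{SGA}. The image of $Q(\cO_w)$ lies in $N_w$ and maps onto $M_\psi(k_w)$. Thus $\rho_{\psi,w}$ is trivial, that is, $N_w=G(L_w)$.

Let $\Sigma$ be the finite set of remaining places. By Lemmas~\ref{pi1} and \ref{sansuc}, $M_\phi(k)$ is dense in $\prod_{w\in\Sigma}M_\phi(k_w)$. The maps $\rho_{\phi,w}$ are surjective with open kernels. So $\cG_\phi(\cO)$, which maps onto $M_\phi(k)$, maps onto $\prod_{w\in\Sigma}G(L_w)/N_w$.
\end{proof}

\section{Patching over the integers}\label{sec4}

\newpara\label{S}
We fix an admissible family $(A_v)$ and keep the notation of (\ref{setup}). Put $L=\Q\ls$ and $L_v=\Q_v\ls$. The field $F$ contains $\Q(t)$. The field $F_v$ contains $\Q_v(t)$, so it is dense in $L_v$.

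We call an integer $m\ge1$ \emph{large} if $A_p=\Z_p\ps$ for all $p\nmid m$. For such $m$ we write
\[
S_m=\{\infty\}\cup\{p : p\mid m\},\qquad B_m=\Z[1/m]\ps .
\]
Then
\begin{equation}\label{inter}
A=\{f\in B_m\mid f\in A_v\text{ for all }v\in S_m\}.
\end{equation}
We shall use the density of $\Z[1/m]$ in $\prod_{p\mid m}\Q_p$.

\subsection{Common denominators}

\begin{lemma}\label{denom}
Let $m$ be large.

$(\mathrm{i})$ Let $d_0\in B_m$ and $d_v\in A_v$, for $v\in S_m$, be nonzero. Then some nonzero $D\in A$ lies in $d_0B_m$ and in every $d_vA_v$.

$(\mathrm{ii})$ If $h\in\Frac(B_m)$ lies in $F_v$ for every $v\in S_m$, then $h\in F$.
\end{lemma}

\begin{proof}
(i) After multiplying by powers of $t$, we may assume that $d_0$ and the $d_v$ have the same order at $t=0$. Then $r_v=d_0/d_v$ is a unit of $\Q_v\ps$. Let $c_v$ be its constant term, and choose an integer $e_0>0$ such that $c_pe_0\in\Z_p$ for all $p\mid m$.

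We construct $e=\sum_{n\ge0}e_nt^n\in B_m$ recursively. For $n\ge 1$, the coefficient of $t^n$ in $r_ve$ is $c_ve_n+b_{v,n}$, where $b_{v,n}\in\Q_v$ depends only on $e_0,\dots,e_{n-1}$. Choose $e_n\in\Z[1/m]$ such that $c_pe_n+b_{p,n}\in\Z_p$ for all $p\mid m$. Adding an integer multiple of $e_0$ to $e_n$ preserves these conditions. So we may also arrange that
\[
|c_\infty e_n+b_{\infty,n}|\le|c_\infty|\,e_0 .
\]
Then $r_ve\in A_v$ for all $v\in S_m$. The element $D=d_0e=d_v(r_ve)$ is nonzero, and it lies in $A$ by \eqref{inter}.

(ii) Choose $d_0$ and the $d_v$ such that $d_0h\in B_m$ and $d_vh\in A_v$. With $D$ as in (i), we have $Dh\in A$ by \eqref{inter}.
\end{proof}

\subsection{Gluing points of a torsor}

\begin{prop}\label{glue}
Let $G$ be a reductive $F$-group and $Y$ a $G$-torsor. Suppose that there is a point $y\in Y(L)$ which, for every place $v$, lies in the closure of $Y(F_v)$ in $Y(L_v)$. Then $Y(F)\neq\emptyset$.
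\end{prop}

\begin{proof}
Fix a closed embedding of $Y$ in an affine space over $F$, and a chart $u:U\to G$ over $F$. Put $d=\dim G$.

\emph{Step 1: rescaling the chart.} Over the complete field $L$, the map $u$ is an analytic isomorphism near $0$. So
\begin{equation}\label{law}
u(x)\,u(z)=u(\Phi(x,z)),
\end{equation}
where $\Phi$ is a $d$-tuple of convergent power series over $L$, equal to $x+z$ modulo terms of degree at least $2$.

Replace $u(x)$ by $u(t^rx)$. This multiplies the part of $\Phi$ of degree $j$ by $t^{r(j-1)}$. For $r$ large enough, we get
\[
\Phi(x,z)=x+z+t\,\Psi(x,z),\qquad\Psi\in\bigl(\Q[x,z]\ps\bigr)^d .
\]
We may also assume that $U$ contains the nonvanishing locus of a polynomial that has coefficients in $\Q\ps$ and is congruent to $1$ modulo $t$. Then \eqref{law} is an identity in the Tate algebra $L\langle x,z\rangle$. It therefore holds for all $x,z\in\Q_v\ps^d$ and all $v$, with the same $r$.

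The set $V_v=u(\Q_v\ps^d)$ is a neighbourhood of $1$ in $G(L_v)$. By (\ref{chart}), it lies in the closure of $G(F_v)$. Likewise $V=u(\Q\ps^d)$ is a neighbourhood of $1$ in $G(L)$, and $V\subseteq V_v$. Hence every point of $yV$ satisfies the hypothesis made on $y$.

\emph{Step 2: bounding the denominators.} The ring $B=\bigcup_mB_m$ is a discrete valuation ring with completion $\Q\ps$. It is henselian, because a simple root modulo $t$ lifts in $B_m$ once $m$ is sufficiently divisible. Its fraction field contains $F$. Since $Y$ is smooth, $Y(\Frac(B))$ is dense in $Y(L)$. So there are a large integer $m$ and a point
\[
y_0\in yV\cap Y(\Frac(B_m)).
\]
By Step 1, for each $v\in S_m$ we can choose $y_v\in Y(F_v)$ and $a_v\in\Q_v\ps^d$ such that $y_v=y_0\,u(a_v)$.

\emph{Step 3: rounding.} We construct $x=\sum x_nt^n\in B_m^d$ and $z_v=\sum z_{v,n}t^n\in A_v^d$ such that
\begin{equation}\label{eq}
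x=\Phi(a_v,z_v)\qquad\text{for all }v\in S_m .
\end{equation}
In degree $n$, this equation reads $x_n=z_{v,n}+b_{v,n}$. Here $b_{v,n}\in\Q_v^d$ is the coefficient of $t^n$ in $a_v+t\Psi(a_v,z_v)$. It depends only on $a_v$ and on $z_{v,0},\dots,z_{v,n-1}$.

Choose $x_n\in\Z[1/m]^d$ with $x_n-b_{p,n}\in\Z_p^d$ for all $p\mid m$. After adding an element of $\Z^d$, we may assume that the entries of $x_n-b_{\infty,n}$ have absolute value at most $1/2$. Put $z_{v,n}=x_n-b_{v,n}$. Then $z_p\in\Z_p\ps^d$ for $p\mid m$, and $z_\infty$ has bounded coefficients. So $z_v\in A_v^d$ for all $v\in S_m$, and \eqref{eq} holds.

Consider the point $y_1=y_0\,u(x)\in Y(\Frac(B_m))$. By \eqref{law} and \eqref{eq},
\[
y_1=y_0\,u(a_v)\,u(z_v)=y_v\,u(z_v)\in Y(F_v)\qquad\text{for all }v\in S_m .
\]
By Lemma~\ref{denom}~(ii), the coordinates of $y_1$ lie in $F$.
\end{proof}

\section{Proofs of the main results}\label{sec5}

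\begin{proof}[Proof of Theorem~$\ref{thmA}$]
Twisted forms and Weil restrictions of $G$ are again semisimple and simply connected. By twisting and Shapiro's lemma, it suffices to take $K=F$ and to show that a $G$-torsor $Y$ with a point $y_v\in Y(F_v)$ for every $v$ has an $F$-point.

Since $F_v\subseteq L_v$, Proposition~\ref{HP} gives a point $y\in Y(L)$. Write $y_v=yg_v$ with $g_v\in G(L_v)$. By Proposition~\ref{WA}, there is $g\in G(L)$ such that $g\in g_vN(G,L_v)$ for every $v$. Then
\[
yg\in y_v\,N(G,L_v)\qquad\text{for every }v .
\]
By Lemma~\ref{harder}~(ii), the group $N(G,L_v)$ lies in the closure of $G(F_v)$. So $yg$ lies in the closure of $Y(F_v)$ for every $v$. Proposition~\ref{glue} now gives $Y(F)\neq\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thmB}$]
For each place $v$ of $\Q$, we have
\[
k(X)\otimes_{\Q(t)}\Q_v(t)=\prod_{w\mid v}k_w(X).
\]
So after Weil restriction, $Y$ is a torsor under a simply connected $\Q(t)$-group and has a point over every $\Q_v(t)$. For any admissible family, $\Q_v(t)\subseteq F_v$, and so $Y(F)\neq\emptyset$ by Theorem~\ref{thmA}. Example (c) of (\ref{setup}) gives (i).

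For (ii), choose equations for $Y$ with coefficients in $\Z[t]$ and homogenize them with a new variable $h_0$. By example (a), they have a solution in $\Z\ps$ with $h_0\neq0$. Let $R\subseteq\Z\ps$ be the henselization of $\Z[t]$ along the ideal $(t)$. By the Artin--Popescu approximation theorem for excellent henselian pairs \cite{Pop}, every solution in $\Z\ps$ is a $t$-adic limit of solutions in $R$. A sufficiently close one still has $h_0\neq0$. The elements of $R$ are algebraic over $\Q(t)$, which proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{corC}$]
Take $A_v=\Q_v\ps$ for $v=\infty$ and for $v\mid N$, and $A_p=\Z_p\ps$ otherwise. Then $A=\Z[1/N]\ps$. Let $Y$ be a $G$-torsor with a point over $K_w$ for every $w\in\Omega_K$. By Theorem~\ref{thmA}, it suffices to find a point over each $K\otimes_FF_v$.

The algebra $K\otimes_F\Q\ls$ is the product of the completions of $K$ at the valuations above the $t$-adic valuation of $F$. So $Y$ has a point over it, and hence over $K\otimes_FF_v$ for $v=\infty$ and for $v\mid N$.

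Let $p\nmid N$ and let $K'$ be a factor of $K\otimes_FF_p$. It is the fraction field of a two-dimensional complete local domain that is finite over $\Z_p\ps$. A divisorial valuation $w'$ of $K'$ is nonnegative on $\Z_p\ps$ and positive on some nonzero $f\in\Z_p\ps$. By Lemma~\ref{denom}~(i), the ideal $f\,\Z_p\ps$ contains a nonzero element of $A$. So $w'$ restricts to a nontrivial discrete valuation of $K$, and $Y(K'_{w'})\neq\emptyset$.

The almost simple factors of $G_{K'}$ are still of the listed types, and $p\notin S(G_{K'})$. For such groups, Hu's theorem \cite[Thm.~1.7]{Hu} says that a torsor with points at all divisorial valuations of $K'$ is trivial. Hence $Y(K')\neq\emptyset$.
\end{proof}

\begin{thebibliography}{CTPS}
\small

\bibitem[Bo]{Bo} A. Borel, \emph{Linear Algebraic Groups}, 2nd ed., Springer, 1991.

\bibitem[Bv]{Bv} M. Borovoi, Abelianization of the second nonabelian Galois cohomology, \emph{Duke Math. J.} 72 (1993).

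\bibitem[BT2]{BT2} F. Bruhat and J. Tits, Groupes r\'eductifs sur un corps local II, \emph{Publ. Math. IH\'ES} 60 (1984).

\bibitem[BT3]{BT3} F. Bruhat and J. Tits, Groupes alg\'ebriques sur un corps local III, \emph{J. Fac. Sci. Univ. Tokyo} 34 (1987).

\bibitem[\v{C}e]{Ce} K. \v{C}esnavi\v{c}ius, Kneser--Tits over fields of cohomological dimension $\le2$, with an appendix by A. Bouthier and F. Scavia, arXiv:2611.27803.

\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene, R\'esolutions flasques des groupes lin\'eaires connexes, \emph{J. reine angew. Math.} 618 (2008).

\bibitem[CTPS]{CTPS} J.-L. Colliot-Th\'el\`ene, R. Parimala and V. Suresh, Patching and local-global principles for homogeneous spaces over function fields of $p$-adic curves, \emph{Comment. Math. Helv.} 87 (2012).

\bibitem[CTS]{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, La $R$-\'equivalence sur les tores, \emph{Ann. Sci. \'Ecole Norm. Sup.} 10 (1977).

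\bibitem[GP1]{GP1} P. Gille and R. Parimala, A local-global principle for twisted flag varieties, arXiv:2301.07572.

\bibitem[GP2]{GP2} P. Gille and R. Parimala, Local-global principle for over semiglobal fields, arXiv:2406.17355.

\bibitem[Hb1]{Hb1} D. Harbater, Convergent arithmetic power series, \emph{Amer. J. Math.} 106 (1984).

\bibitem[Hb2]{Hb2} D. Harbater, Galois covers of an arithmetic surface, \emph{Amer. J. Math.} 110 (1988).

\bibitem[HHK]{HHK} D. Harbater, J. Hartmann and D. Krashen, Applications of patching to quadratic forms and central simple algebras, \emph{Invent. Math.} 178 (2009).

\bibitem[Hd1]{Hd1} G. Harder, Eine Bemerkung zum schwachen Approximationssatz, \emph{Arch. Math.} 19 (1968).

\bibitem[Hd2]{Hd2} G. Harder, Bericht \"uber neuere Resultate der Galoiskohomologie halbeinfacher Gruppen, \emph{Jber. Deutsch. Math.-Verein.} 70 (1968).

\bibitem[Hu]{Hu} Y. Hu, Hasse principle for simply connected groups over function fields of surfaces, arXiv:1203.1075.

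\bibitem[PP]{PP} R. Parimala and R. Preeti, Hasse principle for classical groups over function fields of curves over number fields, \emph{J. Number Theory} 101 (2003).

\bibitem[PPS]{PPS} R. Parimala, R. Preeti and V. Suresh, Local-global principle for reduced norms over function fields of $p$-adic curves, \emph{Compos. Math.} 154 (2018).

\bibitem[PS]{PS} R. Parimala and V. Suresh, Local-global principle for classical groups over function fields of $p$-adic curves, \emph{Comment. Math. Helv.} 97 (2022).

\bibitem[Po]{Po} J. Poineau, Raccord sur les espaces de Berkovich, \emph{Algebra Number Theory} 4 (2010).

\bibitem[Pop]{Pop} D. Popescu, General N\'eron desingularization and approximation, \emph{Nagoya Math. J.} 104 (1986).

\bibitem[Pr]{Pr} R. Preeti, Classification theorems for hermitian forms, the Rost kernel and Hasse principle over fields with $cd_2(k)\le3$, \emph{J. Algebra} 385 (2013).

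\bibitem[Sa]{Sa} J.-J. Sansuc, Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres, \emph{J. reine angew. Math.} 327 (1981).

\bibitem[SGA3]{SGA} M. Demazure and A. Grothendieck, \emph{Sch\'emas en groupes II}, Lecture Notes in Math. 152, Springer, 1970.

\bibitem[Ti]{Ti} J. Tits, Reductive groups over local fields, \emph{Proc. Sympos. Pure Math.} 33, Part 1, Amer. Math. Soc., 1979.

\end{thebibliography}

\end{document}
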